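\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newcommand{\bbR}{\mathbb R}\newcommand{\bbZ}{\mathbb Z}\newcommand{\bbC}{\mathbb C}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}\newcommand{\cR}{\mathcal R}\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}\newcommand{\la}{\lambda}\newcommand{\ti}{\tilde}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title[Density of Absolutely Continuous Spectrum]{Uniform Density of Ergodic Jacobi Matrices with Purely Absolutely Continuous Spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over every strictly ergodic Cantor system, the continuous sampling functions whose Jacobi matrices almost surely have purely absolutely continuous spectrum are dense in the uniform norm. The approximating coefficients are given by theta series of infinite genus. Pure point spectrum is dense as well, and purely singular continuous spectrum is generic.
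\end{abstract}
\maketitle

\section{Introduction}

Let $T$ be a homeomorphism of a compact metric space $X$ with an ergodic probability measure $\mu$. Denote by $\cJ(X)$ the set of pairs $(a,b)$ of real continuous functions on $X$ with $a>0$, equipped with the uniform norm. Consider the Jacobi matrices
\begin{equation}
(J_x\psi)(n)=a_n\psi(n+1)+b_n\psi(n)+a_{n-1}\psi(n-1),\quad \psi\in\ell^2(\bbZ),\ x\in X.
\end{equation}
Here and below $f_n=f(T^nx)$, and we say that the site $n$ lies in $Y\subset X$ if $T^nx\in Y$.

The basic examples with absolutely continuous spectrum are the algebro-geometric ones. Their spectrum consists of finitely many intervals, and their coefficients are quasi-periodic and expressed by theta functions \cite{BGHT}. For orthogonal polynomials on the unit circle, quasi-periodicity was proved by Geronimo and Johnson \cite{GJ}. The corresponding theta function formulas were derived by Geronimo, Gesztesy, and Holden \cite{GGH}, whose paper is our starting point. Sodin and Yuditskii \cite{SY} proved almost periodicity for a large class of spectra with infinitely many gaps.

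The Kotani--Last conjecture asserted that absolutely continuous spectrum always forces almost periodicity. Avila \cite{Av} disproved it. He found weakly mixing potentials with an absolutely continuous component on the lattice, and with purely absolutely continuous spectrum in the continuum. Volberg and Yuditskii \cite{VY} found Jacobi matrices with purely absolutely continuous spectrum which are not almost periodic, although they are measurable functions of a group rotation (see also \cite{DY}). In these works the dynamics is constructed together with the operator.

For prescribed dynamics the general results point the other way. Aperiodic potentials taking finitely many values have no absolutely continuous spectrum (Kotani \cite{Ko}), and neither do generic continuous ones (Avila and Damanik \cite{AD1}). Avila and Damanik \cite{AD2} recently showed that potentials with everywhere positive Lyapunov exponent are dense. To our knowledge, density of absolutely continuous spectrum has been established only in the limit-periodic case, where periodic approximants are available \cite{AS}.

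Our main result, Theorem \ref{main}, is the following. \emph{If $T$ is any minimal, uniquely ergodic homeomorphism of a Cantor set, then the pairs $(a,b)$ for which $J_x$ almost surely has purely absolutely continuous spectrum are dense in $\cJ(X)$.} The system may be mixing or have positive entropy, and the operator to be approximated is arbitrary. It follows that singular continuous spectrum is generic over every such system. For Schr\"odinger operators, Boshernitzan and Damanik \cite{BD} obtained generic continuous spectrum under a repetition hypothesis on the dynamics. Corollary \ref{c2} gives versions of the theorem for all uniquely ergodic and all ergodic systems.

We perturb both $a$ and $b$. The problem with $a\equiv1$ prescribed, and the problem of continuous approximants on a connected space, are not settled here.

Section \ref{s2} writes the theta function as a sum over particle configurations, a form that survives in infinite genus. Section \ref{s3} approximates an arbitrary operator by such a sum, with one eigenvalue attached to each site. Section \ref{s4} merges a fixed proportion of the eigenvalues into narrow bands, and uses the others to keep all bands exactly reflectionless. Section \ref{s5} iterates this step. Appendix \ref{A} contains the potential theory and two lemmas used throughout.

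\section{Theta Series and Particle Configurations}\label{s2}

For $n\in\bbZ$, let $\cA_n$ consist of the sets $A\subset\bbZ$ for which $A^+=A\cap(n,\infty)$ and $A^-=(-\infty,n]\setminus A$ are finite and of equal cardinality. Put
\[
d(A)=\sum_{m\in A^+\cup A^-}|m-n-\tfrac12|,\qquad f[A]=\sum_{m\in A^+}f_m-\sum_{m\in A^-}f_m .
\]
An \emph{inversion} of $A$ is a pair $i<j$ with $i\notin A$, $j\in A$. There are $d(A)$ inversions, each has $j-i\le d(A)$, and $(\#A^+)^2\le d(A)$. The sets with $d(A)=d$ correspond to the partitions of $d$, so their number is $e^{O(\sqrt d)}$.

Given real sequences $s$, $\xi$ and numbers $K_{ij}=K_{ji}\ge0$, choose $q$ with $q_{m+1}-q_m=s_m$ and define
\begin{equation}\label{w}
\begin{gathered}
w(A)=e^{-q[A]}\prod_{\text{inversions}}K_{ij},\qquad Z_n=\sum_{A\in\cA_n}w(A),\\
\Xi_n=Z_n^{-1}\sum_{A\in\cA_n}w(A)\,\xi[A],
\end{gathered}
\end{equation}
\begin{equation}\label{ab}
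a_n^2=e^{-s_n}Z_{n+1}Z_{n-1}/Z_n^2,\qquad b_n=\xi_n+\Xi_n-\Xi_{n-1}.
\end{equation}
Note that $Z_n\ge1$. For bounded $\xi$ the series converge uniformly if, for some $C,\theta>0$,
\begin{equation}\label{dec}
w(A)\le Ce^{-\theta d(A)},\quad A\in\cA_n,\ n\in\bbZ.
\end{equation}

Finite Jacobi matrices are of this form. Let $J_W$ act on a finite interval $W\subset\bbZ$, and label its eigenvalues $\la_j$ and normalized eigenvectors $\psi_j$ by $j\in W$ in any order. For $A\subset W$ with $\#A=\#W_{\le n}$, Vandermonde's determinant gives Heine's formula
\begin{equation}\label{heine}
P_n(A):=\big(\det[\psi_j(i)]_{j\in A,\,i\le n}\big)^2
=\frac1{\tau_n}\prod_{j\in A}\psi_j(\min W)^2\prod_{\substack{i,j\in A\\ i<j}}(\la_i-\la_j)^2,
\end{equation}
where $\tau_n/\tau_{n-1}=\prod_{i\in W,\,i<n}a_i^2$. By the Cauchy--Binet formula, $P_n$ is a probability measure and
\begin{equation}\label{marg}
P_n(j\in A)=\sum_{i\le n}\psi_j(i)^2 .
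\end{equation}
Put $K_{ij}=(\la_i-\la_j)^{-2}$, $\xi=\la$, and $e^{-q_m}=\psi_m(\min W)^2\prod_{i<m}(\la_m-\la_i)^2$, and restrict the sums \eqref{w} to $A^\pm\subset W$. Then $P_n=w/Z_n$, and \eqref{ab} holds. All choices of distinct $\la_j$ and of $s$ occur in this way.

Next let $E$ be the union of a finite family $\cB$ of disjoint bands. We use the measures $\nu_u$, $u\in\bbR^\cB$, their energy $Q(u)$, and their first moment $\xi(u)$ from Appendix \ref{A}. For $\phi\in\bbR^\cB$ put
\begin{equation}\label{tau}
H(u)=Q(u)+\phi\cdot u,\qquad \tau_n=\sum_{u\in\bbZ^\cB,\ \Sigma u=n}e^{-H(u)},
\end{equation}
where $\Sigma u=\sum_Bu_B$. Write $\langle\,\cdot\,\rangle_n$ for averages with the weights $e^{-H(u)}/\tau_n$. Formula \eqref{fg} below is the Poisson dual of the classical theta function representation; such sums over filling numbers are familiar from random matrix theory \cite{BDE}. We give a direct proof. Throughout, $\rho_n$ denotes the spectral measure of the vector $\delta_n$, and $G_n(z)=\int(z-t)^{-1}d\rho_n(t)$.

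\begin{lemma}\label{lfg}
The Jacobi matrix with coefficients
\begin{equation}\label{fg}
a_n^2=\tau_{n+1}\tau_{n-1}/\tau_n^2,\qquad b_n=\langle\xi\rangle_n-\langle\xi\rangle_{n-1}
\end{equation}
has its spectrum in $E$. In the interior of $E$, the boundary values of $G_n$ are continuous and purely imaginary. Moreover,
\begin{equation}\label{trace}
\rho_n(B)=\langle u_B\rangle_n-\langle u_B\rangle_{n-1},\quad B\in\cB.
\end{equation}
\end{lemma}

\begin{proof}
For $u\in\bbZ^\cB$ the function $D_u(z)=\exp\int\log(z-t)\,d\nu_u(t)$ is single-valued off $E$. Its boundary values on $B$ satisfy $D_u^+D_u^-=e^{-2Q(1_B,u)}$. Define
\[
\psi_n=\frac1{\sqrt{\tau_{n-1}\tau_n}}\sum_{\Sigma u=n-1}e^{-H(u)}D_u,\qquad
\chi_n=\frac1{\sqrt{\tau_{n-1}\tau_n}}\sum_{\Sigma u=n}e^{-H(u)}D_u^{-1}.
\]
The substitution $u\mapsto u+1_B$ gives
\begin{equation}\label{jump}
\psi_n^\pm=f_B^\mp\chi_n^\mp\ \text{ on }B,\qquad f_B=e^{H(1_B)}D_{1_B}.
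\end{equation}
With $k_n=(\tau_{n-1}/\tau_n)^{1/2}$ we have $a_n=k_n/k_{n+1}$ and, at infinity,
\begin{equation}\label{asy}
\psi_n=k_nz^{n-1}\big(1-\langle\xi\rangle_{n-1}z^{-1}+O(z^{-2})\big),\quad
\chi_n=k_n^{-1}z^{-n}\big(1+O(z^{-1})\big).
\end{equation}

Thus $\cW_n=a_n(\psi_{n+1}\chi_n-\psi_n\chi_{n+1})$ tends to $1$ at infinity. By \eqref{jump}, $f_B\cW_n$ changes sign across $B=[\alpha,\beta]$, so $f_B\cW_n/\sqrt{(z-\alpha)(z-\beta)}$ is analytic near $B$. Both $f_B$ and the square root wind once around $B$. Hence the winding number of $\cW_n$ around $B$ counts the zeros of this analytic function. By the argument principle there are no such zeros, and $\cW_n$ has no zeros off $E$. So $1/\cW_n$ has only inverse square root singularities, at the band edges.

Let $\Psi=a_n\psi_{n+1}+(b_n-z)\psi_n+a_{n-1}\psi_{n-1}$, and form $\hat\Psi$ in the same way from $\chi$. This pair satisfies \eqref{jump}, and \eqref{asy} gives $\Psi=O(z^{n-2})$, $\hat\Psi=O(z^{-n})$. For $m=n-1,n$, the function $(\Psi\chi_m-\psi_m\hat\Psi)/\cW_{n-1}$ is therefore entire and $O(1/z)$. Hence $\Psi=\hat\Psi=0$, and $\cW=\cW_n$ is independent of $n$.

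Let $\nu_{u_0}$ be the equilibrium measure of $E$, and write $u=nu_0+v$. Then $H(u)=H(nu_0)+H(v)$, and $v$ runs over a translate of a fixed lattice in $\{\Sigma v=0\}$. Consequently $a_n^{\pm1}$ and $b_n$ are bounded, and
\[
|\psi_n|\le C(z)e^{ng(z)},\qquad |\chi_n|\le C(z)e^{-ng(z)},
\]
where $g>0$ is the Green function of $\bbC\setminus E$. So $(z-J)^{-1}$ exists off $E$ and has the kernel $\psi_{\min(m,n)}\chi_{\max(m,n)}/\cW$. In particular $G_n=\psi_n\chi_n/\cW$, and $G_n^+=-G_n^-$ on $E$.

Finally, let a dot denote $\partial/\partial\phi_B$ and put $F=(\dot\psi_n\chi_n-\psi_n\dot\chi_n)/\cW$. Differentiating \eqref{jump} shows that $F$ has the same jump as $G_n$ on $B$, and no jump on the other bands. Hence $\rho_n(B)=\lim_{z\to\infty}zF(z)=2\dot k_n/k_n$, which is \eqref{trace}.
\end{proof}

Now let $\cB_1\subset\cB_2\subset\cdots$ be finite families of disjoint bands, with union $\cB$. By their minimum property, the energies $Q_k(u)$ decrease to a quadratic form $Q(u)$ on finitely supported vectors. We write $Q(B,B')$ for its matrix.

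\begin{lemma}\label{linf}
Suppose the moments $\xi_k(1_B)$ are uniformly bounded and converge to numbers $\xi(B)$. Let $(B_m)_{m\in\bbZ}$ be a sequence in $\cB$ that takes every value infinitely often in both directions. Assume that
\begin{equation}\label{balinf}
\sum_{m\le i<m'}\big(s_i-2Q(B,B_i)\big)=0
\end{equation}
whenever $m<m'$ are consecutive occurrences of $B$. Put $\xi_m=\xi(B_m)$, and let $K_{ij}=e^{2Q(B_i,B_j)}$ if $B_i\ne B_j$ and $K_{ij}=0$ otherwise. If \eqref{dec} holds, then the spectral measures of the matrix \eqref{ab} are carried by $\bigcup_{B\in\cB}B$, and they are absolutely continuous in the interior of each band.
\end{lemma}

\begin{proof}
Let $u(A)=\sum_{m\in A,\,m>0}1_{B_m}-\sum_{m\notin A,\,m\le0}1_{B_m}$ and $u_n=u((-\infty,n])$. The map $A\mapsto u(A)$ is a bijection from $\{A\in\cA_n: w(A)\neq0\}$ onto the finitely supported integer vectors with $\Sigma u=n$.

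By \eqref{balinf}, we can choose $\phi$ so that $H(u_m)-H(u_{m-1})=q_m$ for all $m$. Adding a site $m$ to a set $A$ then increases $H(u(A))$ by
\[
q_m+2\sum_{j\in A,\,j>m}Q(B_m,B_j)-2\sum_{i\notin A,\,i<m}Q(B_i,B_m).
\]
The two sums run over the inversions destroyed and created, respectively. Hence $w(A)=e^{H(u_n)-H(u(A))}$ whenever $w(A)\ne0$. So \eqref{ab} coincides with \eqref{fg}, formed with all of $\cB$.

Apply Lemma \ref{lfg} to $\cB_k$ with the same $\phi$. Since $Q_k\ge Q$, the terms of \eqref{tau} are dominated by their limits. Also $\|u(A)-u_n\|_1\le2d(A)$. By \eqref{dec} and dominated convergence, the finite-gap matrices converge entrywise, and so $\rho_n^{(k)}\to\rho_n$ weakly. Since $B$ is closed, \eqref{trace} gives
\[
\rho_n(B)\ge\langle u_B\rangle_n-\langle u_B\rangle_{n-1}.
\]
The right-hand sides sum to $n-(n-1)=1$, which proves the first claim.

The functions $iG_n^{(k)}$ have positive real part in the upper half-plane, and they keep it when reflected across the interior of $B$. They form a normal family. Hence $G_n$ continues analytically across the interior of $B$.
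\end{proof}

From now on $(X,T,\mu)$ is a strictly ergodic Cantor system, and $I=(-\frac13,\frac13)$. Following the terminology of P\"oschel \cite{Po}, we call a function $h$ on $Y\subset X$ \emph{distal}, with constant $\gamma>0$, if
\begin{equation}\label{distal}
|h(x)-h(T^nx)|\ge\gamma e^{-\sqrt{|n|}}\quad\text{whenever }x,T^nx\in Y,\ n\ne0.
\end{equation}
A \emph{configuration} consists of the following data:
\begin{itemize}
\item a finite, possibly empty, family $\cB$ of disjoint bands;
\item disjoint nonempty clopen sets $X_B$, $B\in\cB$, with $U=X\setminus\bigcup X_B\neq\emptyset$;
\item a continuous distal function $\la\colon U\to I\setminus E$ with nowhere dense range;
\item a function $s\in C(X)$.
\end{itemize}
Put $\sigma(x)=\delta_{\la(x)}$ on $U$, and let $\sigma(x)=\omega_B$, the equilibrium measure of $B$, on $X_B$. A \emph{link} of $B$ is an interval $[m,m')$ between consecutive sites in $X_B$. We require that every link be \emph{balanced}:
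\begin{equation}\label{bal}
\sum_{m\le i<m'}\big(s_i-2Q(\omega_B,\sigma_i)\big)=0 .
\end{equation}
Set $\xi_m=\xi(\sigma_m)$. Set $K_{ij}=0$ if $i$ and $j$ lie in the same $X_B$, and $K_{ij}=e^{2Q(\sigma_i,\sigma_j)}$ otherwise. The configuration is \emph{convergent} if \eqref{dec} holds uniformly in $x$. In that case \eqref{ab} defines an element of $\cJ(X)$.

\section{Approximation by Localized Operators}\label{s3}

In this section $(a,b)\in\cJ(X)$ is locally constant with $2\|a\|+\|b\|<\frac14$, and $J_W$ is the restriction of $J_x$ to an interval $W$. We cut all orbits into \emph{blocks} of length $N$ or $N+1$, as in Appendix \ref{A}. Constants do not depend on $x$ or $N$.

\begin{lemma}\label{lgood}
For each small $\eps>0$ there is $\theta>0$ with the following property. For all large $N$, one can add to $b$ a locally constant function of modulus at most $\eps$ so that, for all $x$ and all intervals $W$ with $\#W\le4N$:
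\begin{itemize}
\item[$(i)$] the eigenvalues of $J_W$ are at least $N^{-5}$ apart;
\item[$(ii)$] its normalized eigenvectors satisfy $|\psi(i)\psi(j)|\le N^7e^{-\theta|i-j|}$.
\end{itemize}
\end{lemma}

\begin{proof}
First add independent variables $v_i$, uniform in $[-\eps,\eps]$. Minami's estimate holds for any Hermitian background \cite{Mi,CGK}. It bounds the probability of two eigenvalues in a given interval of length $t$ by $C_\eps(t\,\#W)^2$. So $(i)$ fails for a given $W$ with probability $O(N^{-3})$.

For $z\in[-1,1]$ let
\[
M_i=\frac1{a_i}\begin{pmatrix}z-b_i-v_i&-1\\a_i^2&0\end{pmatrix},\qquad M_{ij}=M_j\cdots M_i .
\]
We use Furstenberg's argument \cite{Fu} (cf.\ \cite{KS}). The operators $(\pi(g)f)(p)=|gp|^{-1}f(gp/|gp|)$ are unitary on $L^2(S^1)$, and we claim that $\|\mathbb E\,\pi(M_{i+1}M_i)\|$ is bounded away from $1$.

Otherwise, take weak limits of $|f|^2dp$ for almost maximizing $f$. For some values of the parameters we obtain a measure $\nu$ on the projective line such that $(M_{i+1}M_i)^{-1}\nu$ is independent of $(v_i,v_{i+1})$. Then $\nu$ is invariant under unipotent matrices fixing $(1,0)^\top$, and under unipotent matrices fixing $M_{i+1}(1,0)^\top$. These directions differ, so this is impossible.

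Testing on constant functions gives $\mathbb E\|M_{ij}\|^{-1}\le Ce^{-5\theta(j-i)}$ for some $\theta>0$. Hence, except with probability $O(N^{-3})$,
\begin{equation}\label{tm}
\int_{-1}^1\|M_{ij}(z)\|^{-1}dz\le N^3e^{-5\theta(j-i)}.
\end{equation}

We remove the randomness by the method of conditional probabilities. To each block attach the event that $(i)$ or \eqref{tm} fails on some interval of length at most $4N$ starting in it. This event has probability $O(1/N)$ and involves five consecutive blocks. Color the blocks with nine colors, in a locally constant way, so that any five consecutive blocks have different colors.

Fix the $v_i$ one color at a time. A block of the current color affects five events, none of which involves another block of that color. By Markov's inequality, its variables can be chosen so that these five conditional probabilities grow at most by the factor $6$. In the end every event has conditional probability $O(6^5/N)<1$, so none occurs. Each choice depends on one of finitely many local patterns, so $v$ is locally constant.

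It remains to deduce $(ii)$. Let $i<j$, let $G(z)=(J_W-z)^{-1}(i,j)$, and let $t\le1$ be the distance from $z$ to the spectrum of $J_W$. By Cramer's rule, each entry of $G M_{ij}$ is a bounded multiple of $\det(J_W-z+F)/\det(J_W-z)$, where $F$ is bounded and supported on the rows and columns $i,j$. Thus $|G|\,\|M_{ij}\|\le Ct^{-4}$.

Put $t_0=|\psi(i)\psi(j)|N^{-5}/4$. By $(i)$, $|G|\ge1$ within distance $t_0$ of the eigenvalue of $\psi$. So \eqref{tm} gives $t_0^5\le CN^3e^{-5\theta(j-i)}$, which implies $(ii)$.
\end{proof}

\begin{lemma}\label{lstart}
The pair $(a,b)$ is a uniform limit of pairs defined by convergent configurations without bands.
\end{lemma}

\begin{proof}
Perturb $b$ as in Lemma \ref{lgood}. We approximate the perturbed pair with an error that tends to $0$ as $N\to\infty$. Put $\ell=(\log N)^2$. To the block $(n_k,n_{k+1}]$ attach the window $W_k=(n_k-N,n_{k+1}+N]$.

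\emph{Step 1: Labels.} Call $\sum_i i\,\psi(i)^2$ the position of an eigenvector $\psi$. By $(ii)$, $|\psi(i)|\le N^Ce^{-\theta|i-p|}$ if $\psi$ has position $p$. For every $n$ choose, in a locally constant way, $t_n\in[n,n+1]$ at distance at least $N^{-2}$ from all positions in all windows.

Order the eigenvectors of each window $W$ first by the interval $(t_n,t_{n+1}]$ containing their position, and then by eigenvalue. Label them by the points of $W$ in this order. A dimension count shows that $\psi_m$ has position $m+O(\ell)$. Call $A$ \emph{local at $n$} if it differs from $W_{\le n}$ only within distance $C\ell$ of $n$. By \eqref{marg}, the nonlocal sets have total $P_n$-probability at most $N^{-10}$.

Define $e^{-r_m}=P_m(W_{\le m})/P_{m-1}(W_{<m})$. The sequence $s$ associated with $J_W$ in Section \ref{s2} is then
\begin{equation}\label{sr}
s_m=r_{m+1}-r_m-2\log a_m .
\end{equation}
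For $m\notin A$, formula \eqref{heine} gives
\begin{equation}\label{ratio}
\frac{P_n(A\cup\{m\})}{P_{n-1}(A)}
=e^{-r_m}\,\frac{\prod_{i\in A}(\la_m-\la_i)^2}{\prod_{i<m}(\la_m-\la_i)^2}\,
\frac{\prod_{i<m}a_i^2}{\prod_{i<n}a_i^2}.
\end{equation}
Let $n$ maximize $|\psi_m(n)|$, and let $\Omega_n$ be the exterior product of the $\delta_i$, $i\in W_{\le n}$. Expanding $\psi_m(n)=\langle\Omega_n,\Omega_{n-1}\wedge\psi_m\rangle$ in the eigenbasis yields
\[
(4N)^{-1/2}\le\sum_{A\not\ni m}\big(P_{n-1}(A)\,P_n(A\cup\{m\})\big)^{1/2}.
\]
Nonlocal sets contribute at most $N^{-5}$. So for some local $A$ both probabilities in \eqref{ratio} exceed $e^{-C\ell}$. For this $A$ all but $O(\ell)$ factors in \eqref{ratio} cancel, and $(i)$ gives $|r_m|\le\ell^2$.

\emph{Step 2: Adjacent windows agree.} By $(i)$ and $(ii)$, the eigenpairs of $W_{k-1}$ and $W_k$ with positions within $N/2$ of $n_k$ have partners in the other window, up to errors $O(e^{-cN})$. This correspondence preserves the order.

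Let $\Pi_j$ be the projection onto $\psi_j$, and $\chi$ the projection onto the sites $\le n$ of the window. Then
\[
F:=\sum_{j\in A}\Pi_j-\chi=\sum_{j\in A}(1-\chi)\Pi_j-\sum_{j\notin A}\chi\Pi_j .
\]
Suppose $|n-n_k|\le N/3$, and suppose $A$ contains all eigenvectors positioned below $n_k-N/3$ and none positioned above $n_k+N/3$. The last expression shows that $F$ changes by $O(e^{-cN})$ in trace norm when we pass to the other window and the corresponding set.

Now $\operatorname{tr}F=\#A-\#W_{\le n}$ is an integer. Taking for $A$ an initial segment, we see that partners carry the same label. If the trace vanishes, then $P_n(A)^2=\det(1-F^2)$, so $P_n(A)$ also changes by $O(e^{-cN})$. Apply this to the set $A$ found in Step 1. By \eqref{ratio}, both windows give the same $\la_m$ and $r_m$, up to $O(e^{-cN})$, for $|m-n_k|\le N/4$.

For $m\in(n_k,n_{k+1}]$ take $\la_m$ and $r_m$ from $W_k$. This defines locally constant functions on $X$. Define $s$ by \eqref{sr}. By Lemma \ref{lsolve}, with no equation to solve, we may change $\la$ by at most $e^{-\sqrt N}$ so that it becomes distal with constant $ce^{-\sqrt N}$ and has nowhere dense range. We now have a configuration without bands. Within distance $N/4$ of a block, its data agree with those of the window up to $O(e^{-\sqrt N})$.

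\emph{Step 3: Convergence.} Let $\Lambda$ be an interval with $\#\Lambda\le N/4$, and let $\operatorname{Re}z\in I$, $\operatorname{Im}z=N^{-6}$. Applying $(ii)$ to the corner entry of $(J_\Lambda-z)^{-1}$ gives
\[
|\det(J_\Lambda-z)|\ge N^{-C}e^{\theta\#\Lambda}\prod_{i\in\Lambda}a_i .
\]
Eigenvectors of the window positioned in $\Lambda$, at distance at least $\ell$ from its ends, are approximate eigenvectors of $J_\Lambda$. So all but $O(\ell)$ of the $\la_i$, $i\in\Lambda$, lie within $N^{-10}$ of distinct eigenvalues of $J_\Lambda$. Therefore
\begin{equation}\label{ly}
\sum_{i\in\Lambda}\log\frac{a_i}{|\la_i-z|}\le C\ell^2-\theta\,\#\Lambda .
\end{equation}

Take $\operatorname{Re}z=\la_m$ and replace $z$ by $\la_m$. This changes each term by $O(1/N)$, except at the sites with $|\la_i-\la_m|<N^{-5}/4$. Those sites are at least $N/4$ apart. By Lemma \ref{lcount}, the ones within distance $R$ of $m$ contribute $O(R/\sqrt N)$. Subdividing long intervals, we obtain
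\begin{equation}\label{ly2}
\sum_{i\in\Lambda}\log\frac{a_i}{|\la_i-\la_m|}\le C\ell^2-\frac\theta2\,\#\Lambda
\end{equation}
for every interval $\Lambda\not\ni m$ adjacent to $m$. In the same way, $-\log|\la_p-\la_h|\le C\log N+C|p-h|/\sqrt N$.

If $A^+=\{p\}$ and $A^-=\{h\}$, the weight is therefore
\begin{align*}
w_{hp}&=\frac{e^{r_h-r_p}\prod_{h\le i<p}a_i^2}
{(\la_p-\la_h)^2\prod_{h<i\le n}(\la_i-\la_h)^2\prod_{n<i<p}(\la_i-\la_p)^2}\\
&\le e^{C\ell^2-\theta(p-h)/2}.
\end{align*}
For general $A$, Cauchy's determinant identity gives $w(A)=\big(\det[\pm w_{hp}^{1/2}]_{h\in A^-,\,p\in A^+}\big)^2$, where the sign is that of $\la_p-\la_h$. With $k=\#A^+\le d(A)^{1/2}$ we get
\[
w(A)\le(k!)^2e^{Ck\ell^2-\theta d(A)/2}\le e^{C'\ell^4-\theta d(A)/4}.
\]
So the configuration is convergent.

The terms with $d(A)>N^{1/4}$ contribute $O(N^{-9})$ to $\log Z_n$ and to $\Xi_n$. The same holds for the sums of the window, where these sets are nonlocal. The remaining weights agree with those of the window up to factors $1+O(N^{-10})$. Since \eqref{ab} is exact for the window, the lemma follows.
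\end{proof}

\section{Opening of Spectral Bands}\label{s4}

\begin{lemma}\label{lstep}
Let a convergent configuration and $\eps>0$ be given. Then there is a configuration, marked by tildes, which retains all the bands $B$ and sets $X_B$ and satisfies
\begin{gather}
\mu(\ti U)\le\tfrac34\mu(U),\qquad\|\ti s-s\|+\|\ti\xi-\xi\|\le\eps,\label{st1}\\
\ti w(A)\le e^{\eps d(A)}w(A)\quad\text{for all }A,\label{st2}\\
\ti w(A)\ge e^{-\eps d(A)}w(A)\quad\text{if }d(A)\le1/\eps.\label{st3}
\end{gather}
\end{lemma}

\begin{proof}
Let $\theta$ be as in \eqref{dec}, and put $\kappa=\min(\eps,\theta)/300$. We use a small parameter $\delta$ and a large parameter $M$. Constants are independent of both. The symbol $o(1)$ denotes a quantity that tends to zero uniformly when first $M\to\infty$ and then $\delta\to0$.

\emph{Step 1: Two reserves.} A level set of $\la$ meets each orbit at most once, so it has measure zero. Since $\la(U)$ is nowhere dense, we can split $U$ into nonempty clopen sets $Y_1,Y_2,V$ with disjoint images under $\la$ and with $\mu(V)\ge\frac9{10}\mu(U)$.

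Let $g_B(t)=\partial_tQ(\omega_B,\delta_t)$ and $\cR=C(X\setminus U)$. Functions on clopen sets are extended by zero. For $y\in C(Y_1\cup Y_2)$ and $r\in\cR$, define $\cL_0(y,r)\in\cR$ by its value at the first site of a link $[m,m')$ of $B$:
\[
\cL_0(y,r)_m=r_{m'}-r_m-2\sum_{m\le i<m'}g_B(\la_i)y_i .
\]
We claim that $\cL_0$ maps $C(Y_j)\oplus\cR$ onto $\cR$ for $j=1$ and for $j=2$.

By \eqref{cauchy}, a nontrivial linear combination of the $g_B$ has finitely many zeros, whereas $\la(Y_j)$ is infinite. So $Y_j$ contains $\#\cB$ nonempty clopen sets such that the vectors $(g_B(\la(x)))_B$, with one $x$ taken from each set, always form a basis of $\bbR^\cB$. Cut the orbits into blocks so long that each visits all these sets.

Given $f\in\cR$, there is a unique $y$, supported on the first such visits in each block, for which every function $f1_{X_B}+2g_B(\la)y$ has zero sum over every block. This function then equals $r_B\circ T-r_B$ with $r_B$ continuous. Setting $r=r_B$ on $X_B$ gives $\cL_0(y,r)=f$.

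\emph{Step 2: The new bands.} Partition $V$ into finitely many nonempty clopen sets $V_k$, indexed by integers, with $|\la-k\delta|\le\delta$ on $V_k$. Pick $x_k\in V_k$ and put $\eta=\delta^{1/4}$. Let $f_k\in C(X)$ be the function $s-2Q(\sigma(x_k),\sigma(\cdot))$, modified on $U$ by replacing $|\la-\la(x_k)|$ with $\max(|\la-\la(x_k)|,\eta)$ in the logarithmic term of \eqref{Gam}.

Apply \eqref{dec} at $x_k$ to $A=(-\infty,-R-1]\cup\{0\}$. This gives
\[
\sum_{-R\le i<0}f_k(T^ix_k)\ge\theta R-\log C,\qquad\text{so}\quad L_k:=\int f_k\,d\mu\ge\theta .
\]

Let $n_k=\lfloor\mu(V_k)M/3\rfloor$. Cut the successive visits to $V_k$ into runs of length $3n_k$ or $3n_k+1$, and number each run from $0$. The visit numbered $t<3n_k$ has \emph{species} $(k,t\bmod n_k)$ and \emph{type} $\lfloor t/n_k\rfloor\in\{0,1,2\}$. A visit numbered $3n_k$ has species $(k,*)$ and type $1$. By unique ergodicity, distinct sites of one species are at least $M/4$ apart. Consecutive sites of one species and of type $0$ are $(1+o(1))M$ apart.

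Choose $\vartheta_t\in[0,1]$, $t\in\bbZ/n_k\bbZ$, one after another, with $|\vartheta_t-\vartheta_{t'}|\ge\frac1{10}\operatorname{dist}(t,t')^{-2}$. At each step the excluded set has measure less than $1$. Put $\vartheta_*=2$, and give the species $(k,t)$ the \emph{center} $\zeta=\delta(k+\vartheta_t/4)$. For sites $i,j$ of different species,
\begin{equation}\label{cent}
|\zeta_i-\zeta_j|\ge\frac{\delta}{40\min(|i-j|,M)^2}.
\end{equation}

For each species $(k,t)$ with $t\neq*$, create a band $B$ with midpoint $\zeta$ and length determined by
\begin{equation}\label{width}
2\log(4/|B|)=(L_k-8\kappa)M .
\end{equation}
Let $X_B$ consist of the points of that species of type $0$. Each link of $B$ contains one site of type $1$ and one of type $2$ of the same species; we call them its \emph{couplers}. Let $\ti Y_j$ be the union of $Y_j$ and the points of type $j$. Then $\ti U=\ti Y_1\cup\ti Y_2$ has measure at most $\frac34\mu(U)$.

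For $(y,r)$ in the unit ball of $C(\ti U)\oplus\cR$ define
\[
\ti s=s+\sqrt\delta\,(r\circ T-r),\qquad
\ti\la=\begin{cases}
\la+\sqrt\delta\,y&\text{on }Y_1\cup Y_2,\\
\zeta+(-1)^je^{-\kappa M(2+y)}&\text{on points of type }j=1,2 .
\end{cases}
\]
On points of type $0$ we write $\ti\la=\zeta$. Then $|\ti\la-\la|\le\sqrt\delta$ on $U$.

\emph{Step 3: Estimates valid on the whole ball.} There are at most $M$ new bands, each of length at most $e^{-\theta M/3}$. They are at distance at least $\frac12e^{-3\kappa M}$ from each other and from $\ti\la(\ti U)$.

By Lemma \ref{lpot}, we may compute $\ti Q(\ti\sigma_i,\ti\sigma_j)$ and $\ti\xi$ with the old family of bands, at the cost of an error $O(e^{-\theta M/5})$. By the gradient estimate for harmonic functions, the same holds for $\partial_t\ti Q(\omega_B,\delta_t)$ at $t\in\ti\la(\ti U)$. With the same error, a new $\omega_B$ may be replaced by the point mass at its center, except in the diagonal term $\ti Q(\omega_B,\omega_B)=\log(4/|B|)+O(1)$. In particular, \eqref{st1} holds.

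For a site $m$ in $U$, let $S_m$ be the set of sites $i$ in $U$ with $|\la_i-\la_m|<2\eta$. For other sites put $S_m=\emptyset$. Each $S_m$ lies in just one of $Y_1,Y_2,V$. By \eqref{distal}, its points are at least $D=(\log\delta)^2/25$ apart. By \eqref{Gam},
\begin{equation}\label{far}
\ti Q(\ti\sigma_m,\ti\sigma_i)=Q(\sigma_m,\sigma_i)+o(1),\quad i\notin S_m.
\end{equation}

Let $m$ lie in $V$. Apply Lemma \ref{lcount} to $S_m$ with the metric $|\zeta_i-\zeta_j|+\delta M^{-2}$, $i\ne j$. By \eqref{cent} and the spacing within a species, we may take $\gamma=c\delta$. For different species this metric is comparable to $|\ti\la_i-\ti\la_j|$. Hence
\begin{equation}\label{near}
\sum_i\big(1+\big|\log|\ti\la_i-\ti\la_m|\big|\big)=o(1)R,
\end{equation}
where the sum runs over the $i\in S_m$ with $|i-m|\le R$ whose species differs from that of $m$.

\emph{Step 4: Balancing the links.} Define $F(y,r)\in C(X\setminus\ti U)$ at the first site of each link as the left-hand side of \eqref{bal} for the new data. We divide it by $\sqrt\delta$ for old bands and by $2\kappa M$ for new bands.

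Define a linear map $\cL$ as $\cL_0$ on old links, and as $-y_i-y_j$ on a new link with couplers $i,j$. By Step 1 and the open mapping theorem, $\cL$ satisfies the hypotheses of Lemma \ref{lsolve} for $\ti Y_1,\ti Y_2$, with $C_*$ independent of $\delta$ and $M$. We show that $F(0)$ and the Lipschitz constant of $F-\cL$ are $o(1)$.

Old links have bounded length and were balanced. At $(y,r)=0$ the energies have moved by at most $2\delta$, so $F(0)=O(\sqrt\delta)$ there. The derivative of $F-\cL$ in the variables on $Y_1\cup Y_2$ is $O(\sqrt\delta)$. In the other $y$-variables it is $O(\delta^{-1/2}Me^{-\kappa M})$, and in $r$ it vanishes.

Now consider a link $[m,m')$ of a new band coming from $V_k$, at $(y,r)=0$. By \eqref{width}, the site $m$ and the two couplers contribute
\[
-(L_k-8\kappa)M-8\kappa M+O(1)=-L_kM+O(1).
\]
A site $i\notin S_m$ contributes $f_k(T^ix)+o(1)$. The remaining sites contribute $o(1)M$, by \eqref{near}. The sum of $|f_k|$ over $S_m\cap[m,m')$ is $O(M|\log\delta|/D)=o(1)M$. By unique ergodicity, the sum of $f_k$ over the link is $(L_k+o(1))M$. So $F(0)=o(1)$.

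On this link $r$ cancels, since it vanishes at $m$ and $m'$. The derivative of $F$ with respect to each of the two couplers is $-1+o(1)$. The variables on $Y_1\cup Y_2$ contribute $O(\sqrt\delta)$ in total, because their energies stay away from $\la(V)$. By \eqref{cent}, all other variables contribute $O(\delta^{-1}M^3e^{-\kappa M})$.

Apply Lemma \ref{lsolve} with $y^0=\la/\sqrt\delta$ on $Y_1\cup Y_2$ and $y^0=0$ elsewhere. We obtain a zero of $F$ for which $\ti\la(\ti U)$ is nowhere dense. Moreover, $\ti\la$ is distal with constant $c\sqrt\delta$ on $Y_1$ and on $Y_2$, and with constant $ce^{-3\kappa M}$ on the points of any one species and one type $j\ne0$. These finitely many sets have disjoint compact images. So $\ti\la$ is distal on $\ti U$, and we have a configuration.

\emph{Step 5: The weights.} We claim that for all $m$ and $R$,
\begin{equation}\label{cost}
\sum_{0<|i-m|\le R}\log^+(\ti K_{im}/K_{im})\le100\kappa R,
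\end{equation}
where terms with $\ti K_{im}=0$ are omitted. (If $K_{im}=0$, then $\ti K_{im}=0$.)

Sites outside $S_m$ contribute $o(1)R$ by \eqref{far}. For $i\in S_m$ the summand is at most $C+2|\log|\ti\la_i-\ti\la_m||$. If $m$ lies in $Y_1\cup Y_2$, these terms sum to $o(1)R$ by Lemma \ref{lcount}. If $m$ lies in $V$, then \eqref{near} covers the other species.

The sites of the species of $m$ are at least $M/4$ apart. Those of a different type have $|\ti\la_i-\ti\la_m|\ge e^{-3\kappa M}$, so they contribute at most $(48\kappa+o(1))R$. Those of the same type are omitted if the type is $0$. Otherwise they contribute at most $(48\kappa+o(1))R$, by Lemma \ref{lcount}. This proves \eqref{cost}.

Every inversion $(i,j)$ of $A\in\cA_n$ has an endpoint $m\in A^+\cup A^-$ with $j-i\le2|m-n-\frac12|$. Also, $q[A]$ is a sum of $d(A)$ values of $s$. So \eqref{cost} gives $\ti w(A)\le e^{(200\kappa+o(1))d(A)}w(A)$, which implies \eqref{st2}. If $d(A)\le1/\eps<D$, then all inversions are covered by \eqref{far}, and \eqref{st3} follows.
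\end{proof}

\section{Density of Absolutely Continuous Spectrum}\label{s5}

\begin{theorem}\label{main}
Let $T$ be a minimal, uniquely ergodic homeomorphism of a Cantor set $X$, with invariant measure $\mu$. Let $(a,b)\in\cJ(X)$ and $\eps>0$. Then there is $(\hat a,\hat b)\in\cJ(X)$ with
\[
\|\hat a-a\|_\infty+\|\hat b-b\|_\infty<\eps
\]
such that $\hat J_x$ has purely absolutely continuous spectrum for $\mu$-almost every $x$.
\end{theorem}

\begin{proof}
By scaling, approximation by locally constant functions, and Lemma \ref{lstart}, we may assume that $(a,b)$ comes from a configuration satisfying \eqref{dec}. Apply Lemma \ref{lstep} repeatedly with $\eps_k=2^{-k}\eps_0$, $k\ge1$, where $\eps_0\le\theta/2$. By \eqref{st2}, all the resulting configurations satisfy \eqref{dec} with the constants $C$ and $\theta/2$.

By \eqref{st1}--\eqref{st3}, the functions $s$, $\xi$, and each weight $w(A)$ converge uniformly on $X$. Their limits tend uniformly to the initial ones as $\eps_0\to0$. Hence the coefficients \eqref{ab} converge uniformly to a pair $(\hat a,\hat b)\in\cJ(X)$, which is within $\eps$ of $(a,b)$ for small $\eps_0$.

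The measure of $U$ tends to zero. So for almost every $x$, each site $m$ eventually belongs to some $X_{B_m}$. By minimality, every band occurs infinitely often in both directions. A link has finitely many sites, so \eqref{bal} passes to the limit and gives \eqref{balinf}. The limiting weights are those of Lemma \ref{linf}.

By that lemma, the singular part of every spectral measure of $\hat J_x$ is carried by the band edges. These form a countable set independent of $x$. A fixed number is almost surely not an eigenvalue of an ergodic Jacobi matrix (Pastur \cite{Pa}). This completes the proof.
\end{proof}

The next consequence follows the pattern of Simon's Wonderland theorem \cite{Si}.

\begin{corollary}\label{c1}
Let $(X,T,\mu)$ be as in Theorem \ref{main}. The pairs for which $J_x$ has pure point spectrum for every $x$ are dense in $\cJ(X)$. The pairs for which $J_x$ almost surely has purely singular continuous spectrum form a dense $G_\delta$.
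\end{corollary}

\begin{proof}
The matrix of a convergent configuration without bands is the entrywise limit of the finite matrices with the same data $\la,s$. By \eqref{marg},
\[
\rho_n(\{\la_m\})\ge P_n(m\in A)-P_{n-1}(m\in A),\qquad P_n=w/Z_n .
\]
The right-hand sides sum to $1$, so the spectrum is pure point. The first claim now follows from Lemma \ref{lstart}.

The functionals $\sum_t\rho(\{t\})^2$ and $\int\min(1,d\rho/dt)\,dt$ are infima of weakly continuous functionals of $\rho$. So their $\mu$-averages at $\rho=\rho_0$ are upper semicontinuous on $\cJ(X)$, and their zero sets are $G_\delta$ sets. The first is dense by Theorem \ref{main}, and the second by the first claim.
\end{proof}

\begin{corollary}\label{c2}
Let $\eps>0$. In each of the following cases there are bounded measurable $\hat a,\hat b$ on $X$, with $\inf\hat a>0$, such that $\hat J_x$ almost surely has purely absolutely continuous spectrum and the stated estimate holds.
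\begin{itemize}
\item[$(i)$] $T$ is a uniquely ergodic homeomorphism of a compact metric space, $\mu$ is nonatomic, and $(a,b)\in\cJ(X)$. Then $|\hat a-a|+|\hat b-b|<\eps$ everywhere.
\item[$(ii)$] $T$ is an invertible ergodic transformation of a nonatomic standard probability space, and $a>0$ and $b$ are bounded and measurable. Then $|\hat a-a|+|\hat b-b|<\eps$ outside a set of measure $\eps$.
\end{itemize}
\end{corollary}

\begin{proof}
For $(i)$, code the orbits by a sequence of finite partitions with null boundaries and diameters tending to zero. This gives a zero-dimensional extension which is one-to-one over a set of full measure, and hence uniquely ergodic. The support of its invariant measure is a strictly ergodic Cantor system. Apply Theorem \ref{main} there, and leave $(a,b)$ unchanged on the exceptional null set.

For $(ii)$, the Jewett--Krieger theorem \cite{Kr} says that the system is isomorphic to a strictly ergodic Cantor system. Apply Lusin's theorem and then Theorem \ref{main}.
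\end{proof}

\begin{example}
Theorem \ref{main} applies to the Fibonacci and Thue--Morse Hamiltonians. Corollary \ref{c2}$(i)$ applies to the almost Mathieu operator, at every coupling and irrational frequency, and to the skew-shift. Each of these is thus a norm limit of Jacobi matrices over the same dynamics with purely absolutely continuous spectrum. Corollary \ref{c2}$(ii)$ applies to the Anderson model.

The exceptional set in $(ii)$ cannot be dropped. Let $a\equiv1$, and let the $b_n$ be independent with values $0$ and $10$. Almost surely, every Jacobi matrix within norm distance $\frac12$ of $J_x$ has one right limit with spectrum in $[-3,3]$ and another with spectrum in $[7,13]$. The same is true at $-\infty$. The absolutely continuous spectrum of a half-line operator lies in the spectrum of each of its right limits \cite{LS}, so it is empty.
\end{example}

\appendix
\section{Logarithmic Potentials and Distal Functions}\label{A}

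We refer to \cite{ST} for potential theory. A \emph{band} is a nondegenerate compact subinterval of $I=(-\frac13,\frac13)$. Put $\Phi^\nu(z)=-\int\log|z-t|\,d\nu(t)$. The energy $\int\Phi^\nu d\nu$ is positive definite on signed measures of finite energy on $I$. The equilibrium measure $\omega_B$ has potential $\log(4/|B|)$ on $B$.

Let $E$ be the union of a finite family $\cB$ of disjoint bands $[\alpha_B,\beta_B]$. For $u\in\bbR^\cB$ there is a unique signed measure $\nu_u$ on $E$ with $\nu_u(B)=u_B$ whose potential is constant on each band. It is given by
\begin{equation}\label{cauchy}
\int\frac{d\nu_u(t)}{z-t}=p_u(z)\prod_{B\in\cB}\big((z-\alpha_B)(z-\beta_B)\big)^{-1/2},
\end{equation}
where $p_u$ is a polynomial of degree less than $\#\cB$. Put
\[
Q(u,v)=\int\Phi^{\nu_u}d\nu_v,\qquad Q(u)=Q(u,u),\qquad \xi(u)=\int t\,d\nu_u(t),
\]
and let $1_B$ denote the coordinate vectors. Then $\Phi^{\nu_u}=Q(1_B,u)$ on $B$. Moreover, $Q(u)$ is the least energy of a signed measure on $E$ with the masses $u_B$.

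For $\sigma=\omega_B$, $B\in\cB$, put $\sigma^\cB=\nu_{1_B}$. For a probability measure $\sigma$ compactly supported off $E$, put $\sigma^\cB=\sigma-\sigma_E+\nu_u$, where $\sigma_E$ is the balayage of $\sigma$ onto $E$ and $u_B=\sigma_E(B)$. If $\cB=\emptyset$, put $\sigma^\cB=\sigma$. In each case $\sigma^\cB-\sigma$ lives on $E$ and has zero mass on every band, and the potential $\Phi_\sigma^\cB$ of $\sigma^\cB$ is constant on every band. Define
\[
Q(\sigma_1,\sigma_2)=\int\Phi_{\sigma_1}^\cB\,d\sigma_2=\int\Phi_{\sigma_1}^\cB\,d\sigma_2^\cB,\qquad
\xi(\sigma)=\int t\,d\sigma^\cB(t).
\]
This $Q$ is symmetric, and $Q(\omega_B,\omega_{B'})=Q(1_B,1_{B'})$.

\begin{lemma}\label{lpot}
Let $\cB\subset\ti\cB$. Let $\sigma$ be supported off the bands of $\ti\cB$, or be the equilibrium measure of one of them. Then
\[
\sup_\bbC\big|\Phi_\sigma^{\ti\cB}-\Phi_\sigma^\cB\big|\le\sum_{B\in\ti\cB\setminus\cB}\operatorname{osc}_B\Phi_\sigma^\cB .
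\]
The change in $\xi(\sigma)$ is at most an absolute constant times the same sum.
\end{lemma}

\begin{proof}
The difference $h$ is the continuous potential of a measure with zero mass on every band. Its range on the sphere is an interval containing $h(\infty)=0$.

Suppose the intervals $h(B)$, $B\in\ti\cB$, do not cover this range. Pick an uncovered regular value $t\ne0$. The bounded one of the sets $\{h>t\}$, $\{h<t\}$ contains each band entirely or not at all, so it has zero charge. But the flux of $\nabla h$ through its boundary is nonzero, a contradiction.

Since $h$ is constant on the old bands, the inequality follows. The change in $\xi$ is a coefficient in the expansion of $h$ at infinity.
\end{proof}

Comparison with the empty family shows that
\begin{equation}\label{Gam}
Q(\delta_t,\delta_z)=-\log|t-z|+\Gamma(t,z),
\end{equation}
where $\Gamma$ is locally bounded on $(\bbC\setminus E)^2$. It is harmonic in each variable, and hence locally Lipschitz. The functions $\xi(\delta_t)$ and $Q(\omega_B,\delta_t)$ are smooth off $E$.

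We use three standard facts about a strictly ergodic Cantor system. They also apply to its first return maps on nonempty clopen sets.
\begin{itemize}
\item Birkhoff averages of continuous functions converge uniformly.
\item For each $N$, some clopen set cuts all orbits into blocks of length $N$ or $N+1$. (Take a clopen set with return times at least $N^2$ and subdivide.)
\item For each $n$ there is a locally constant coloring with $2n+1$ colors such that distinct sites at distance at most $n$ have different colors. (Color the cells of a fine clopen partition one after another.)
\end{itemize}

\begin{lemma}\label{lcount}
Let $\Delta$ be a metric on $S\subset\bbZ$, and let $0<\gamma\le1$. Suppose that $|i-j|\ge D$ and $\Delta(i,j)\ge\gamma e^{-\sqrt{|i-j|}}$ for distinct $i,j\in S$. Then, for $m\in S$ and $R>0$,
\[
\sum_{i\in S,\ 0<|i-m|\le R}\log^+\frac1{\Delta(i,m)}\le2R\Big(\frac{\log(2/\gamma)}D+\frac2{\sqrt D}\Big).
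\]
\end{lemma}

\begin{proof}
The points with $\Delta(i,m)<e^{-t}$, including $m$, are at mutual distance at least $D_t=\max\big(D,(t-\log(2/\gamma))_+^2\big)$. So at most $2R/D_t$ summands exceed $t$. Integrate over $t>0$.
\end{proof}

The last lemma combines the iteration of Graves \cite{Gr} with alternate rounding of two groups of variables. Direct sums carry the maximum norm.

\begin{lemma}\label{lsolve}
Let $Y_1,Y_2\subset X$ be disjoint clopen sets, $\cR$ and $\mathcal F$ Banach spaces, and $C_*\ge1$. Let $\cL\colon C(Y_1\cup Y_2)\oplus\cR\to\mathcal F$ be linear with $\|\cL\|\le C_*$. Suppose that, for $j=1$ and for $j=2$, every $f\in\mathcal F$ has a preimage in $C(Y_j)\oplus\cR$ of norm at most $C_*\|f\|$. Let $F$ map the closed unit ball to $\mathcal F$, with
\[
\|F(0)\|\le\frac1{8C_*},\qquad\operatorname{Lip}(F-\cL)\le\frac1{2C_*}.
\]
Then, for every $y^0\in C(Y_1\cup Y_2)$, the map $F$ has a zero $(y,r)$ such that $y^0+y$ has nowhere dense range and is distal on each $Y_j$, with a constant depending only on $C_*$.
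\end{lemma}

\begin{proof}
Fix $j$. Subtracting from a point $p$ a preimage of $F(p)$ in $C(Y_j)\oplus\cR$ at least halves $\|F\|$. By iteration, we reach a zero of $F$ within distance $2C_*\|F(p)\|$ of $p$, provided that neighborhood lies in the unit ball. Start with a zero of norm at most $\frac14$.

Put $N_k=2^{k+1}+1$, $t_1=1/(32C_*^2)$, and $t_{k+1}=t_k/(32C_*^2N_k)$. In round $k\ge1$, let $j\equiv k\pmod 2$. Color $X$ with $N_k$ colors so that sites at distance at most $2^k$ have different colors. Change $y$ on $Y_j$ by at most $t_k$, so that $y^0+y$ is locally constant there and takes values in $t_k(\bbZ+l/N_k)$ on color $l$. Then restore $F=0$ by changing only $r$ and the values on $Y_{3-j}$, by at most $4C_*^2t_k$.

All iterates have norm at most $\frac12$, and they converge to a zero of $F$. The changes after round $k$ total at most $8C_*^2t_{k+1}=t_k/(4N_k)$. So the final values of $y^0+y$ on $Y_j$ lie within a quarter spacing of the grid $(t_k/N_k)\bbZ$, for every $k\equiv j\pmod 2$. The range is therefore nowhere dense.

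At distinct sites of $Y_j$ within distance $2^k$, the values differ by at least $t_k/(2N_k)\ge e^{-Ck^2}$. Choosing the least admissible $k$ gives \eqref{distal}.
\end{proof}

\end{document}
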